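# Two-Encoder Rate Regions for Doubly Symmetric Binary Sources: Suboptimality of Berger–Tung Coding and the Exact Sum Rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Berger–Tung inner bound is the standard achievable region for lossy source coding with two separate encoders. It is tight for Gaussian pairs under quadratic distortion, and loose for certain specially constructed sources. Its tightness in the basic discrete case, the doubly symmetric binary source (DSBS) under Hamming distortion, has been open since the 1970s. We show that it is not tight for any sufficiently small crossover probability $p$, even with equal distortion constraints. Its $k$-letter extensions also fail for all $k\le\exp(c\sqrt{\ln(1/p)})$. The proof uses a new code in which one encoder refines a short list of candidates for the description sent by the other. We also determine the exact minimum sum rate whenever $p\le1/100$ and $D_1+D_2\ge2p$, and the entire rate region of the symmetric two-agent binary CEO problem under Hamming distortion at every noise level.

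## I. Introduction

In the two-encoder source coding system, correlated memoryless sources $X^n$ and $Y^n$ are compressed separately, at rates $R_1$ and $R_2$. One decoder receives both messages and reconstructs both sources. We study the source $\mathrm{DSBS}(p)$, in which $X,Y\in\{\pm1\}$ are uniform and $\mathbb P(X\ne Y)=p\in(0,1/2)$. For $D_1,D_2\in[0,1/2]$, let $\mathcal R(D_1,D_2)$ be the set of rate pairs that are asymptotically achievable with expected Hamming distortions at most $D_1$ and $D_2$. The set of achievable tuples $(R_1,R_2,D_1,D_2)$ is closed and convex. The case $D_2=1/2$ is the one-help-one problem.

For $k\ge1$, let $\mathcal R_k(D_1,D_2)$ consist of the pairs satisfying
$$
\begin{aligned}
kR_1&\ge I(X^k;U|V,Q),\qquad kR_2\ge I(Y^k;V|U,Q),\\
k(R_1+R_2)&\ge I(X^k,Y^k;U,V|Q)
\end{aligned}\tag{1}
$$
for some finite-valued $Q,U,V$ with joint law $P_QP_{X^kY^k}P_{U|X^kQ}P_{V|Y^kQ}$, such that some functions $\hat X^k,\hat Y^k$ of $(U,V,Q)$ meet the distortion constraints. The theorem of Berger and Tung [1], [2], applied to blocks of length $k$, states that $\mathcal R_k\subseteq\mathcal R$. The region $\mathcal R_1$ is the Berger–Tung inner bound.

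This bound is tight when one source is reproduced losslessly [3], for Gaussian pairs under quadratic distortion [4], [5], and under logarithmic loss [6]. Chen, Sun, and Xu [7] recently proved tightness at sufficiently low distortions for a class of problems that includes ours. In the other direction, Wagner, Kelly, and Altuğ [8] and Shirani and Pradhan [9] beat the bound in examples built around a common or nearly common component. There, the gap is already present when the component is exactly common, and it survives a small perturbation. That argument says nothing about the DSBS, because the bound is tight at $p=0$.

For the DSBS, the natural single-letter codes are optimal in the neighboring systems. Wyner and Ziv [12] showed this for decoder side information. Yu [11] showed it for the Gray–Wyner system, which has one encoder and two decoders, confirming a conjecture from [10]. To our knowledge, the corresponding question for two encoders has remained open.

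**Question 1.** For the DSBS under Hamming distortion, is $\mathcal R_1(D_1,D_2)=\mathcal R(D_1,D_2)$ for all $D_1,D_2$?

### A. Our Contributions

We answer Question 1 in the negative, and show that no fixed number of letters repairs the bound (Theorem 1). This follows from a new inner bound (Theorem 2) and a converse for the regions $\mathcal R_k$ (Theorem 3).

We also prove that Berger–Tung coding does attain the minimum sum rate when $p\le1/100$ and $D_1+D_2\ge2p$, and we give that rate in closed form (Theorem 4). In this range, its suboptimality therefore lies in how the rate can be divided between the encoders. The same argument solves the symmetric two-agent case of the binary CEO problem under Hamming distortion, a problem noted as open in [15].

The use of a shared quantizer to avoid the Wyner–Ziv rate loss comes from [8]. Running such a quantizer at finite blocklength on nearly identical inputs comes from [9]. Our random codebook is a variant of the Poisson functional representation [14]. The new ingredient is the simultaneous refinement of a whole list of descriptions. The converse in Theorem 4 starts from the single-letterization of Wagner and Anantharam [13], applied with Wyner's common variable [16]. Our contribution there is to solve the resulting nonconvex optimization.

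### B. Notations

Logarithms are natural. We write $h$ for the binary entropy function, $R(D):=\ln2-h(D)$, $a*b:=a(1-b)+b(1-a)$, and $\rho:=1-2p$. Relative entropy is denoted by $\mathrm{KL}$, its binary version by $\mathrm{kl}$, and Hamming distance by $d_{\mathrm H}$. The vector $X_{-i}$ is $X^n$ with coordinate $i$ removed. For $|a|\le1$, let
$$
\Phi(a):=R\Big(\frac{1-a}2\Big)=\sum_{j\ge1}\frac{a^{2j}}{2j(2j-1)}.
$$
Finally,
$$
D_*:=\min\Big\{D_1,\;D_2,\;\frac{D_1+D_2-p}{2(1-p)}\Big\}.
$$

## II. Main Results

### A. Rate Region for DSBS

**Theorem 1 (Suboptimality of Berger–Tung Coding).** There are absolute constants $p_0,c_0,K_0>0$ such that the following hold for all $p\le p_0$. Put $L=\ln(1/p)$ and $\bar D=p\,e^{2c_0\sqrt L}$.

1. If $K_0p\le D_1\le\bar D$ and $D_1*p\le D_2\le1/2$, then $\mathcal R_1(D_1,D_2)\subsetneq\mathcal R(D_1,D_2)$.
2. If $D_1=\bar D\le D_2\le1/2$, then there is $(R_1,R_2)\in\mathcal R(D_1,D_2)$ such that
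$$
(R_1,\;R_2+pL/8)\notin\mathcal R_k(D_1,D_2)\qquad\text{for all }k\le e^{c_0\sqrt L}.
$$

Statement 2 includes both the symmetric problem $D_1=D_2$ and the one-help-one problem. Theorem 1 is a consequence of the next two theorems, proved in Sections IV and V.

**Theorem 2 (Inner Bound).** For every $r>0$ there is $C=C(r)$ with the following property. If $D_*\ge2p$, then $\mathcal R(D_1,D_2)$ contains every pair satisfying
$$
R_1\ge r,\qquad R_2\ge r,\qquad R_1+R_2\ge R(D_*)+C\,p\ln^2(D_*/p).
$$

**Theorem 3 (Converse for Berger–Tung Regions).** For every $\eta>0$ there is $\delta>0$ such that, for all $p$, all $k\ge1$, and all $0<D_1<\delta$, every $(R_1,R_2)\in\mathcal R_k(D_1,D_2)$ satisfies
$$
R_1+R_2\ge R(D_1)+\big(R(D_1)-R_1-\eta\big)\min\Big\{\frac{p\ln(1/D_1)}{(1+\eta)\ln2},\;\frac{\delta D_1}{k}\Big\}.
$$

*Proof of Theorem 1.* Take $r=(\ln2)/4$ and $\eta=0.01$, and let $C,\delta$ be the corresponding constants. Choose $c_0$ with $4Cc_0^2\le0.05$. Choose $K_0\ge2$ such that $C\ln^2K<0.4\,\delta K$ for all $K\ge K_0$.

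For small $p$, in both statements, Theorem 2 gives an achievable pair with $R_1=r$ and
$$
R_1+R_2=R(D_*)+Cp\ln^2(D_*/p)\le R(D_*)+0.05\,pL.\tag2
$$
Moreover, $\ln(1/D_1)=(1-o(1))L$ uniformly as $p\to0$. By Theorem 3, every $(r,R_2')\in\mathcal R_k(D_1,D_2)$ therefore satisfies, for small $p$,
$$
r+R_2'\ge R(D_1)+\min\{0.7\,pL,\;0.4\,\delta D_1/k\}.\tag3
$$

In Statement 1 we have $D_*=D_1$ and $k=1$, so the sum rate in (2) is smaller than the bound (3).

In Statement 2 we have $D_*\ge D_1-p/2\ge p$, and hence $R(D_*)\le R(D_1)+pL/2$. The sum rate in (2) is thus at most $R(D_1)+0.55\,pL$. Since $D_1/k\ge pe^{c_0\sqrt L}$, the minimum in (3) equals $0.7\,pL$ for small $p$. The difference exceeds $pL/8$. ∎

The two terms in Theorem 3 correspond to the two ways in which a Berger–Tung code can let Encoder 2 carry part of the description of $X^n$.

1. Encoder 2 describes some symbols in full. It observes the wrong source, which costs a rate of order $p\ln(1/D_1)$.
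2. Encoder 2 describes all symbols coarsely, and Encoder 1 refines. Encoder 1 does not know the coarse description, which costs a Wyner–Ziv loss of order $D_1$.

Our code follows the second plan with a different coarse quantizer. Encoder 2 reports which balls of a random family contain $Y^n$. Encoder 1 lists all balls that come close to $X^n$. This list is short and usually contains the entire report. Encoder 1 then chooses a single reconstruction that refines every ball on the list.

### B. Sum Rate and CEO Region

In the symmetric binary CEO problem, $S$ is a uniform bit, and $X,Y$ are obtained from $S$ through independent channels $\mathrm{BSC}(q)$. The encoders observe $X^n$ and $Y^n$, and the decoder reconstructs $S^n$ within Hamming distortion $D$.

**Theorem 4 (Exact Sum Rate and CEO Region).**

1. If $p\le1/100$ and $D_1+D_2\ge2p$, then
$$
\min_{(R_1,R_2)\in\mathcal R(D_1,D_2)}(R_1+R_2)=R(D_*),
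$$
and this value is attained in $\mathcal R_1(D_1,D_2)$.
2. For every $q\in(0,1/2)$ and $D\in[q,1/2]$, the rate region of the symmetric binary CEO problem is
$$
\Big\{(R_1,R_2)\in[0,\infty)^2:\;R_1+R_2\ge R\Big(\frac{D-q}{1-2q}\Big)\Big\}.
$$

The proof is given in Section VI.

### C. Implications of Our Results

For $p\le1/100$ and $D_*\ge2p$, Theorems 2 and 4 determine the part of $\mathcal R(D_1,D_2)$ with $R_1,R_2\ge r$ to within $O(p\ln^2(D_*/p))$.

For $D_1=D_2\ge p$, the joint rate-distortion function of the DSBS, which governs the Gray–Wyner region [10], [11], equals $(1-p)R(D_*)$. So for $p\le1/100$, separate encoding costs exactly a factor $1/(1-p)$.

Theorem 1 also shows that the low-distortion threshold of [7] is $O(p)$ for the DSBS.

We do not determine the whole region exactly, and we do not know whether the factor $\ln^2(D_*/p)$ is necessary. The constant $p_0$ produced by our proof is very small, and Question 1 remains open for moderate $p$.

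## III. Preliminaries on Binary Test Channels

For $D\in(0,1/2]$, write $\Lambda:=\ln\frac{1-D}{D}$.

**Lemma 1.** Let $D<1/2$, and let $W$ be a channel with input alphabet $\{\pm1\}$ whose log-likelihood ratios lie in $[-\Lambda,\Lambda]$. Then $W$ is the composition of $\mathrm{BSC}(D)$ with another channel.

*Proof.* Put $W'(z|x)=\big[(1-D)W(z|x)-DW(z|{-x})\big]/(1-2D)$. This is nonnegative and sums to one over $z$. Also $(1-D)W'(z|x)+DW'(z|{-x})=W(z|x)$. ∎

The next lemma isolates the two costs described after Theorem 3. It is proved in Appendix A.

**Lemma 2.** For every $\eta>0$ there is $\delta\in(0,1/2)$ such that the following holds for all $p$ and all $0<D<\delta$. Let $(X,Y)\sim\mathrm{DSBS}(p)$, and let $U-X-Y-V$ be a finite-valued Markov chain. Let $\hat X$ be a function of $(U,V)$, and put $\pi=\mathbb P(X\ne\hat X\,|\,U,V)$. Then
$$
I(X;V)\le\eta+\frac{(1+\eta)\ln2}{p\ln(1/D)}\,I(Y;V|X)+\frac{\mathbb E\,\mathrm{kl}(\pi\|D)}{\delta D}.
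$$

For the last lemma, put $\sigma=\sqrt\rho$ and $g(a)=\Phi(a)-\Phi(\sigma a)$. Given $t\in(0,1)$, define
$$
\beta=\operatorname{artanh}t,\quad\gamma=\operatorname{artanh}(\sigma t),\quad c=\ln\cosh\gamma,\quad\theta=g'(t)=\beta-\sigma\gamma.\tag4
$$
The proof is given in Appendix B.

**Lemma 3.** Let $A,B$ be independent zero-mean random variables with values in $[-1,1]$.

1. For all $p\in(0,1/2)$ and $t\in(0,1)$,
$$
\mathbb E\big[g(A)+g(B)-\theta|A+B|\big]\ge g(t)-\theta t.
$$
2. If $p\le1/100$ and $t\le1-p$, the same inequality holds with $\theta|A+B|$ replaced by
$$
\max\Big\{\theta|A+B|,\;\frac{p\beta}{1-p}|A-B|-c(1+\rho AB)\Big\}.
$$

We also use the bound
$$
H(J)\le\ln\big(2e(1+\mathbb E|J|)\big)\tag5
$$
for integer-valued $J$. It holds because the geometric law maximizes the entropy of $|J|$ for a given mean.

## IV. Proof of Theorem 2

In this section, $C$ denotes constants that depend only on $r$. It suffices to prove the following claim.

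**Claim.** For $2p\le D\le1/2$, the region $\mathcal R(D,D*p)$ contains a pair with $R_1\le r$ and $R_1+R_2\le R(D)+Cp\ln^2(D/p)$.

Indeed, $\mathcal R(D,D*p)$ also contains $(R(D),0)$, and the symmetric statements hold for $\mathcal R(D*p,D)$. Take $D=D_*$. Since $D_1,D_2\ge D$ and $D_1+D_2\ge D+D*p$, the pair $(D_1,D_2)$ dominates a convex combination of $(D,D*p)$ and $(D*p,D)$. Time sharing gives two points of $\mathcal R(D_1,D_2)$ with the required sum rate, one with $R_1\le r$ and one with $R_2\le r$. Every pair in Theorem 2 dominates a point on the segment between them.

### A. Parameters

Set
$$
K=\frac Dp,\quad\tau=\lceil8\ln K\rceil,\quad n=\Big\lfloor\frac{\tau}{4p}\Big\rfloor,\quad\kappa=\max\Big\{1,\;9\ln\frac2r\Big\},\quad\nu=\kappa\tau^2.
$$
Then $\tau\le C\ln K$ and $n\ge\tau/(8p)$.

Suppose first that $h(p)>r/2$ or $\Lambda<5\kappa\tau+1$. In either case $\Lambda\le C\tau$. Let Encoder 2 alone describe $Y$ at the distortion $D'$ defined by $D'*p=D$. Since $D'\ge D-p\ge D/2$,
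$$
R(D')-R(D)\le p\ln(2/D)\le p(\Lambda+\ln4)\le Cp\tau,
$$
which proves the claim in this case. From now on, assume that
$$
h(p)\le r/2,\qquad\Lambda\ge5\kappa\tau+1.\tag6
$$

### B. Codebook and Test Channels

Let $\ell=1/\tau$ and $b=1/(1+e^\ell)$. A *ball* is a pair $(w,m)$, with center $w\in\{\pm1\}^n$ and integer radius $m\ge-\tau$. Let $\omega$ be a random multiset of balls, independent of the sources, whose multiplicities are independent Poisson variables with means
$$
\mu(w,m)=\nu(1-e^{-\ell})(1-b)^ne^{-\ell m}.
$$
The total mean is finite. For $x\in\{\pm1\}^n$ and an integer $j\ge0$, let $\omega_j(x)$ be the part of $\omega$ consisting of the balls with $d_{\mathrm H}(x,w)\le m+j$.

Write $d=d_{\mathrm H}(x,w)$. For $0\le j\le\tau$ and integers $s\ge0$,
$$
\mu(w,d-j+s)=\nu e^{\ell j}\cdot b^d(1-b)^{n-d}\cdot(1-e^{-\ell})e^{-\ell s}.\tag7
$$
Thus $|\omega_j(x)|$ is Poisson with mean $\nu e^{\ell j}$. Given this number, the balls, listed in random order, are i.i.d. Each center is the output of $\mathrm{BSC}(b)^{n}$ with input $x$. Each slack $s$ is geometric, with mean $1/(e^\ell-1)\le\tau$. For $j>\tau$, the same computation gives $\mathbb E|\omega_j(x)|\le\nu e^{\ell j}$.

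**Encoder 2** uses $V=\omega_0(Y^n)$.

**Encoder 1** computes $\omega_\tau(X^n)$. Its size $N$ is Poisson with mean $e\nu$ and is independent of $X^n$. Call the event $N>\tau\Lambda$ an *overflow*.

If there is no overflow, Encoder 1 lists these balls in random order as $(w_1,m_1),\dots,(w_N,m_N)$. Given $N$, the channel from $X^n$ to the centers is memoryless across the $n$ coordinates. In each coordinate, its log-likelihood ratios have absolute value at most $N\ell\le\Lambda$. By Lemma 1, each coordinate channel factors through $\mathrm{BSC}(D)$. Encoder 1 samples the intermediate vector $\hat X^n$ from its conditional law given $X^n$ and the centers, and sets
$$
U=\big(\hat X^n,(w_1,m_1),\dots,(w_N,m_N)\big).
$$
Given $N$, and with $\omega$ averaged out, we then have the Markov chain
$$
X^n-\hat X^n-(w_1,\dots,w_N).\tag8
$$

On overflow, Encoder 1 obtains $\hat X^n$ by passing $X^n$ through an independent $\mathrm{BSC}(D)^n$. It sets $U=(\hat X^n,\star)$, where $\star$ is a flag.

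In both cases, given $N$, the pairs $(X_i,\hat X_i)$ are i.i.d. $\mathrm{DSBS}(D)$. The decoder outputs $\hat X^n$ for both sources, so the distortions are $D$ and $D*p$.

For each value of $\omega$, the variables $U,V$ are finite-valued and form the Markov chain $U-X^n-Y^n-V$. Apply the Berger–Tung theorem for each $\omega$, and average over $\omega$. This shows that $\mathcal R(D,D*p)$ contains the pair given by
$$
nR_1=I(X^n;U|V,\omega),\qquad n(R_1+R_2)=I(X^n,Y^n;U,V|\omega).
$$

### C. The Rate of Encoder 1

Since $h(x)\le2\sqrt{x(1-x)}$, the conditional entropy of a uniform bit given a channel output is at most the Bhattacharyya coefficient of the channel. For $j$ independent uses of $\mathrm{BSC}(b)$, that coefficient is $(\cosh(\ell/2))^{-j}$. By (7), and since $1-1/\cosh(\ell/2)\ge\ell^2/9$ for $\ell\le1$,
$$
\frac1nH(Y^n|V)\le\mathbb E\big[(\cosh(\ell/2))^{-|V|}\big]\le e^{-\nu\ell^2/9}=e^{-\kappa/9}\le\frac r2.
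$$
Hence $R_1\le H(X^n|V)/n\le h(p)+r/2\le r$.

### D. The Sum Rate

By the chain rule and the Markov structure,
$$
n(R_1+R_2)\le I(X^n;U)+I(X^n;\omega|U)+H(V|U,\omega).\tag9
$$

**First term.** Condition on $N$, which is independent of $X^n$. On overflow, $U$ carries information $nR(D)$ about $X^n$. Otherwise, by (8), $\hat X^n$ and the centers together carry exactly $nR(D)$. Given these, the radius $m_j$ is determined by the integer
$$
m_j-d_{\mathrm H}(\hat X^n,w_j)=d_{\mathrm H}(X^n,w_j)-d_{\mathrm H}(\hat X^n,w_j)-\tau+s_j,
$$
where $s_j$ is its slack. This integer has mean absolute value at most $nD+2\tau\le\tau K+2\tau$. By (5),
$$
I(X^n;U)\le nR(D)+e\nu\ln\big(2e(1+\tau K+2\tau)\big)\le nR(D)+C\tau^3.\tag{10}
$$

**Second term.** Let $\omega'$ be $\omega$ with the balls listed in $U$ removed. Given $U$, it is in one-to-one correspondence with $\omega$. Using $P_\omega$ as a reference measure,
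$$
I(X^n;\omega|U)\le\mathbb E\,\mathrm{KL}\big(P_{\omega'|X^n,U}\,\|\,P_\omega\big).
$$
Fix $X^n=x$ and $U$. Without overflow, the law of $\omega'$ is $P_\omega$ conditioned on $\omega_\tau(x)=\emptyset$, because Poisson counts on disjoint sets are independent. The divergence is then $e\nu$. On overflow, the law is $P_\omega$ conditioned on $|\omega_\tau(x)|>\tau\Lambda$, an event whose probability $\alpha$ does not depend on $x$. Therefore
$$
I(X^n;\omega|U)\le e\nu+\alpha\ln(1/\alpha)\le C\tau^2.\tag{11}
$$

**Third term.** Let $F$ be the event that there is an overflow or that $d_{\mathrm H}(X^n,Y^n)>\tau$. The exponential Markov inequality, (6), and $np\le\tau/4$ give
$$
\mathbb P(F)\le e^{-\tau\Lambda+e(e-1)\nu}+e^{-\tau+(e-1)np}\le e^{-\tau}+e^{-\tau/2}\le2K^{-4}.\tag{12}
$$
Outside $F$, the triangle inequality shows that $V$ is a sub-multiset of the list in $U$. It then has at most $2^N$ possible values.

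To handle $F$, put $J=d_{\mathrm H}(\hat X^n,Y^n)$ and $N_j=|\omega_j(Y^n)|$, so that $|V|=N_0$. We always have
$$
V\subseteq\omega_J(\hat X^n)\subseteq\omega_{2J}(Y^n),
$$
and the middle multiset is determined by $(U,\omega,J)$. Let $N_*=\sum_{j\ge0}e^{-2j}N_j$. Then $\mathbb EN_*\le2\nu$, and
$$
\ln\max\{1,N_{2J}\}\le4J+\ln(1+N_*)\le4J+\sqrt{N_*}.
$$
Revealing $\mathbb 1_F$, $J$, and $N_0$, and counting the possible values of $V$, we obtain
$$
H(V|U,\omega)\le\ln2+H(J)+H(N_0)+e\nu\ln2+\mathbb E\big[\mathbb 1_FN_0(4J+\sqrt{N_*})\big].
$$
Here $J$ is binomial with mean $n(D*p)\le\tau K$, and $N_0$ is Poisson with mean $\nu\ge1$. So $H(J)+H(N_0)\le C\tau$ by (5), while $\|J\|_2\le2\tau K$ and $\|N_0\|_4\le C\nu$. By Hölder's inequality and (12), the last expectation is at most
$$
\mathbb P(F)^{1/4}\,\|N_0\|_4\,\big(4\|J\|_2+\sqrt{2\nu}\big)\le CK^{-1}\cdot\nu\cdot\tau K\le C\tau^3.
$$
Thus $H(V|U,\omega)\le C\tau^3$.

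Substituting this bound, (10), and (11) into (9) gives
$$
R_1+R_2\le R(D)+C\tau^3/n\le R(D)+Cp\ln^2K.
$$
This proves the claim, and hence Theorem 2. ∎

## V. Proof of Theorem 3

Let $\delta$ be given by Lemma 2, write $D=D_1$, and take $Q,U,V,\hat X^k$ as in (1). Define
$$
\Delta_1=\tfrac1kI(Y^k;V|X^k,Q),\qquad\Delta_2=h(D)-\tfrac1kH(X^k|U,V,Q).
$$
The sum-rate constraint in (1) reads
$$
R_1+R_2\ge R(D)+\Delta_1+\Delta_2.\tag{13}
$$

Let $\Pi$ be the law of the output of $\mathrm{BSC}(D)^k$ with input $\hat X^k$. The distortion constraint implies
$$
\mathbb E\,\mathrm{KL}\big(P_{X^k|U,V,Q}\,\|\,\Pi\big)\le k\Delta_2.
$$
In particular, $\Delta_2\ge0$. Put $T_i=(Q,X_{-i})$ and $\pi_i=\mathbb P(X_i\ne\hat X_i\,|\,U,V,T_i)$. Expanding the divergence by the chain rule, with coordinate $i$ last, gives
$$
\mathbb E\,\mathrm{kl}(\pi_i\|D)\le k\Delta_2\qquad\text{for every }i.\tag{14}
$$

The $X_i$ are independent given $Q$. Together with the constraint on $R_1$ and $\Delta_2\ge0$, this gives
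$$
\frac1k\sum_iI(X_i;V|T_i)\ge\frac1kI(X^k;V|Q)\ge R(D)-R_1.\tag{15}
$$
The $Y_i$ are independent given $(X^k,Q)$, so
$$
\frac1k\sum_iI(Y_i;V|X_i,T_i)\le\Delta_1.\tag{16}
$$

Given any value of $T_i$, the pair $(X_i,Y_i)$ is $\mathrm{DSBS}(p)$, the chain $U-X_i-Y_i-V$ is Markov, and $\hat X_i$ is a function of $(U,V)$. Apply Lemma 2 conditionally, and average over $T_i$ and $i$. By (14)–(16),
$$
R(D)-R_1-\eta\le\frac{(1+\eta)\ln2}{p\ln(1/D)}\,\Delta_1+\frac{k}{\delta D}\,\Delta_2.
$$
Since $\Delta_1,\Delta_2\ge0$, combining this with (13) proves the theorem. ∎

## VI. Proof of Theorem 4

### A. Achievability

A single active encoder of rate $R(D_*)$ attains the distortions $(D_*,D_**p)$ or $(D_**p,D_*)$. As in Section IV, time sharing between these two codes meets $(D_1,D_2)$.

In the CEO problem, either encoder alone can describe its observation at distortion $(D-q)/(1-2q)$, which gives distortion $D$ for $S$. Time sharing gives the stated region.

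### B. Converse

Represent $X,Y$ as the outputs of two independent binary symmetric channels with a common uniform input $S\in\{\pm1\}$, where $\mathbb E[SX]=\mathbb E[SY]=\sigma$. In the CEO problem, $S$ is the hidden source and $\sigma=1-2q$.

Consider a code with messages $M_1,M_2$. They are independent given $S^n$, and so
$$
n(R_1+R_2)\ge I(S^n;M_1,M_2)+I(X^n;M_1|S^n)+I(Y^n;M_2|S^n)\ge\sum_{i=1}^n\Gamma_i,\tag{17}
$$
where $\Gamma_i=I(S_i;M_1,M_2)+I(X_i;M_1|S^n)+I(Y_i;M_2|S^n)$.

Fix $i$ and $t\in(0,1)$, and use the notation (4). Put $Z=\gamma(\hat X_i+\hat Y_i)/2$. Comparing the posterior of $S_i$ with the law $s\mapsto e^{Zs}/(2\cosh Z)$ gives
$$
I(S_i;M_1,M_2)\ge\mathbb E[ZS_i-\ln\cosh Z].\tag{18}
$$

Now condition on $S_{-i}$, and let $A=\mathbb E[X_i|M_1,S_{-i}]$ and $B=\mathbb E[Y_i|M_2,S_{-i}]$. The conditional law of $(M_1,M_2,S_i,X_i,Y_i)$ is
$$
P(m_1)P(m_2)\,(1+Ax)(1+By)\,P_{SXY}(s,x,y).\tag{19}
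$$
Let $\tilde{\mathbb E}$ denote expectation under $P(m_1)P(m_2)$. Under this law, $A$ and $B$ are independent and have mean zero. The conditional contribution of the last two terms of $\Gamma_i$ is $\tilde{\mathbb E}[g(A)+g(B)]$.

Integrating $1,x,y,s$ against $(1+Ax)(1+By)P_{SXY}$ gives, respectively,
$$
1+\rho AB,\qquad A+\rho B,\qquad B+\rho A,\qquad\sigma(A+B).
$$
We use these formulas to integrate the quantity
$$
ZS_i-\ln\cosh Z-\frac{\beta}{1+\rho}\big(\hat X_iX_i+\hat Y_iY_i\big)
$$
for fixed $(m_1,m_2)$. There are two cases.

- If $\hat X_i=\hat Y_i$, the result is at least $-\theta|A+B|-c(1+\rho AB)$.
- If $\hat X_i\ne\hat Y_i$, the result is at least $-\frac{p\beta}{1-p}|A-B|$.

Since $\tilde{\mathbb E}[1+\rho AB]=1$, Lemma 3 and (18) yield
$$
\Gamma_i-\frac{\beta}{1+\rho}\mathbb E\big[\hat X_iX_i+\hat Y_iY_i\big]\ge g(t)-\theta t-c=\Phi(t)-\beta t.\tag{20}
$$
The equality uses $\Phi(\sigma t)=\sigma t\gamma-c$. Inequality (20) holds for all codes if $p\le1/100$ and $t\le1-p$. It holds for all $p$ and $t$ if $\hat X_i=\hat Y_i$ always.

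For Statement 1, take $t=(1-D_1-D_2)/(1-p)$. The case $t=0$ is trivial, and $D_1+D_2\ge2p$ implies $t\le1-p$. By (17), (20), and the distortion constraints,
$$
R_1+R_2\ge\Phi(t)=R\Big(\frac{D_1+D_2-p}{2(1-p)}\Big).
$$
The point-to-point bounds $R_1+R_2\ge R(D_j)$ for $j=1,2$ complete the proof.

For Statement 2, put $\hat X_i=\hat Y_i=\hat S_i$. Since $\mathbb E[S|X,Y]=\sigma(X+Y)/(1+\rho)$, (17) and (20) give
$$
R_1+R_2\ge\Phi(t)-\beta t+\beta(1-2D)/\sigma.
$$
Take $t=(1-2D)/\sigma$ for $q<D<1/2$. The case $D=q$ follows by letting $t\uparrow1$, and the case $D=1/2$ is trivial. ∎

## Appendix A: Proof of Lemma 2

Fix $\varepsilon=\min\{\eta/8,1/50\}$, so that $(1-2\varepsilon)(1+\eta)>1$. We take $\delta$ sufficiently small in terms of $\eta$. We may assume that $\mathbb E\,\mathrm{kl}(\pi\|D)<\delta D$, since $I(X;V)<1$.

Write $P_x$ for probability given $X=x$. Let $\lambda_U$ and $\lambda_V$ be the log-likelihood ratios $\ln(P_+/P_-)$ of $U$ and $V$. They are independent under each $P_x$, and the ratio for the pair is $\lambda=\lambda_U+\lambda_V$.

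**Step 1: Both ratios concentrate.** Let $\pi_*=1/(1+e^{|\lambda|})$ be the posterior error of the maximum a posteriori decision. Put $\zeta=e^{(\Lambda-|\lambda|)/2}$. Relative entropy is at least one minus the squared Bhattacharyya coefficient, so
$$
\mathrm{kl}(\pi\|D)\ge\mathrm{kl}(\pi_*\|D)\ge\Big(\sqrt{\pi_*(1-D)}-\sqrt{D(1-\pi_*)}\Big)^2\ge\frac D2(\zeta-1)^2.
$$
Hence $\mathbb E(\zeta-1)^2\le2\delta$. For small $\delta$, it follows that
$$
\mathbb E\pi_*\le e^{-\Lambda}\,\mathbb E\zeta^2\le2e^{-\Lambda}.\tag{21}
$$
Thus $|\lambda|$ is close to $\Lambda$, and $\lambda$ has the sign of $X$, with probability tending to one uniformly as $\delta\to0$. For small $\delta$ we therefore have
$$
P_x\big(|x\lambda-\Lambda|\le\varepsilon\big)\ge1-\varepsilon,\qquad x=\pm1.
$$
By independence, fixing a suitable value of $U$ gives a real number $m_x$ with $P_x(|x\lambda_V-m_x|\le\varepsilon)\ge1-\varepsilon$. Consequently, both of the sets
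$$
\mathcal V_x=\{v:|x\lambda_V(v)-m_x|\le2\varepsilon\},\qquad\mathcal U_x=\{u:|x\lambda_U(u)-(\Lambda-m_x)|\le2\varepsilon\}
$$
have $P_x$-probability at least $1-2\varepsilon$.

**Step 2: A dichotomy.** A change of measure gives
$$
P_{-x}(\mathcal V_x)\ge(1-2\varepsilon)e^{-m_x-2\varepsilon}\ge e^{-m_x-5\varepsilon}.
$$
In particular, $m_x\ge-5\varepsilon$.

- If $\mathcal V_+$ and $\mathcal V_-$ intersect, then $m_++m_-\le4\varepsilon$. Hence $|m_\pm|\le9\varepsilon$.
- If they are disjoint, then $P_{-x}(\mathcal V_x)\le2\varepsilon$. Hence $e^{m_\pm}\ge1/(4\varepsilon)$.

The same dichotomy holds for $\mathcal U_\pm$, with $\Lambda-m_\pm$ in place of $m_\pm$.

Suppose that both pairs of sets are disjoint. For $(u,v)\in\mathcal U_+\times\mathcal V_-$,
$$
\min_xP_x(u,v)\ge e^{-2\varepsilon}\min\{e^{-m_-},e^{m_+-\Lambda}\}\,P_+(u)P_-(v)\ge\frac{e^{-2\varepsilon-\Lambda}}{4\varepsilon}P_+(u)P_-(v).
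$$
Therefore
$$
\mathbb E\pi_*=\frac12\sum_{u,v}\min_xP_x(u,v)\ge\frac{(1-2\varepsilon)^2e^{-2\varepsilon}}{8\varepsilon}\,e^{-\Lambda}>2e^{-\Lambda},
$$
contradicting (21). So at least one pair intersects.

**Step 3: Conclusion.** If $\mathcal V_+$ and $\mathcal V_-$ intersect, then $|\lambda_V|\le11\varepsilon$ with probability at least $1-2\varepsilon$. Since $\Phi(a)\le|a|$,
$$
I(X;V)=\mathbb E\,\Phi\big(\tanh(\lambda_V/2)\big)\le8\varepsilon\le\eta.
$$

If $\mathcal U_+$ and $\mathcal U_-$ intersect, then $|\lambda_V|\ge\Lambda-1$ with probability at least $1-2\varepsilon$. Let $\xi\le1/2$ be the smaller posterior probability of $Y$ given $V$. The corresponding probability for $X$ is $\xi*p$, and $h'(\xi*p)=|\lambda_V|$. By concavity of $h$,
$$
I(Y;V|X)=\mathbb E\big[h(\xi*p)-h(\xi)\big]\ge p\,\mathbb E\big[|\lambda_V|(1-2\xi)\big]\ge p\,\mathbb E\Big[|\lambda_V|\tanh\frac{|\lambda_V|}2\Big].
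$$
This is at least $p(1-2\varepsilon)(\Lambda-1)\tanh\frac{\Lambda-1}2$, which exceeds $p\ln(1/D)/(1+\eta)$ for small $\delta$. The right side of the asserted inequality is then at least $\ln2\ge I(X;V)$. ∎

## Appendix B: Proof of Lemma 3

For a function $f$, define
$$
E_f(a,b;t)=f(a)+f(b)-f(t)+\frac{f'(t)}t(t-a)(t-b).
$$
Equivalently,
$$
E_f=\big[f(a)-f(t)-f'(t)(a-t)\big]+\frac{f'(t)}t\,b(a-t)+f(b).\tag{22}
$$

### A. Proof of Statement 1

It suffices to prove that $E_g\ge0$ on $[-1,1]^2$. Indeed, applying this to $(a,b)$ and $(-a,-b)$ gives
$$
g(a)+g(b)+\frac\theta tab-\theta|a+b|\ge g(t)-\theta t,
$$
and $\mathbb E[AB]=0$.

Let $G(a)=a\operatorname{artanh}a$. Then $g(a)=\int_\sigma^1G(va)\,dv/v$, and so
$$
E_g(a,b;t)=\int_\sigma^1E_G(va,vb;vt)\,\frac{dv}v.
$$
We show that $E_G\ge0$ for all $a,b\in(-1,1)$ and $t\in(0,1)$.

**Case $\max\{a,b\}\ge t$.** Say $a\ge t$. The function $G''(x)=2/(1-x^2)^2$ increases on $[0,1)$, and $G(b)\ge b^2$. By (22),
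$$
E_G\ge\frac{(a-t)^2}{(1-t^2)^2}+\frac{G'(t)}t\,b(a-t)+b^2.
$$
This is nonnegative because $0\le G'(t)/t\le2/(1-t^2)$.

**Case $a,b<t$.** If $\min\{a,b\}\le-t$, the assertion is immediate. Otherwise, replacing $a,b$ by their absolute values does not increase $E_G$. By continuity, we may assume $0<a,b<t$.

Write $a=\tanh\alpha$, $b=\tanh\alpha'$, $t=\tanh\beta$, and $u=\beta-\alpha-\alpha'$. Put $\chi(z)=z\coth z$. We have
$$
\frac{G'(t)}t=\chi(\beta)+\frac1{1-t^2},\qquad\frac{(t-a)(t-b)}{1-t^2}=(\sinh u+a\cosh u)(\sinh u+b\cosh u).
$$
Substituting these identities gives
$$
E_G=(1+ab)\sinh^2u+(a+b)(\sinh u\cosh u-u)+ab\big[1+\chi(\beta)-\chi(\alpha)-\chi(\alpha')\big].
$$
The function $\chi$ is increasing and convex on $[0,\infty)$, with $\chi(0)=1$. If $u\ge0$, all three terms are therefore nonnegative.

If $u=-w<0$, then $w<\min\{\alpha,\alpha'\}$, and convexity gives $\chi(\beta)+\chi(w)\ge\chi(\alpha)+\chi(\alpha')$. Using $1+ab\ge a+b\ge2ab$ and $\chi(w)\le w+e^{-w}$, we obtain
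$$
E_G\ge\frac{a+b}2\big(2w-1+e^{-2w}\big)+ab\big(1-\chi(w)\big)\ge ab\big(w-e^{-w}(1-e^{-w})\big)\ge0.
$$

### B. Proof of Statement 2

Define
$$
\Psi(a,b)=g(a)+g(b)-g(t)+\theta t+ab\Big(\frac\theta t-p\,\mathbb 1\{|a|>2t\}-p\,\mathbb 1\{|b|>2t\}\Big).
$$
The last term has mean zero at $(A,B)$. So it suffices to prove
$$
\Psi\ge\theta|a+b|,\tag{23}
$$
$$
\Psi+c(1+\rho ab)\ge\frac{p\beta}{1-p}|a-b|.\tag{24}
$$
We use the series
$$
g(a)=\sum_{j\ge1}\frac{1-\rho^j}{2j(2j-1)}a^{2j},\tag{25}
$$
which gives $g(a)\ge pa^2$, $g''\ge2p$, and $\theta/t\ge2p$.

**Proof of (23).** By symmetry, assume $a\ge|b|$. If $b\le0$ or $a\le2t$, then (23) follows from $E_g\ge0$. Otherwise, (22) gives
$$
E_g\ge p(a-t+b)^2\ge4pb(a-t)\ge2pab,
$$
which covers the two indicator terms.

**Reduction of (24).** Since $\gamma\le\sigma\beta$, we have $\theta\ge2p\beta$. So (24) follows from (23) when $ab\ge0$.

For $ab<0$, put $s=|a-b|/2\in[0,1]$. Then $g(a)+g(b)\ge2g(s)$ and $|ab|\le s^2$. Hence the left side of (24) minus the right side is at least
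$$
F(s)=g(t)+\Big[2g(s)-2g(t)-\frac\theta t(s^2-t^2)\Big]+c(1-\rho s^2)-pTs+ps^2\,\mathbb 1\{s>2t\},
$$
where $T=2\beta/(1-p)$. It remains to show that $F\ge0$.

Put $y=1-\rho s^2\ge2p$ and $y_0=1-\rho t^2=e^{-2c}$. By (25) and $1-\rho^j\ge2jp\rho^{j-1}$, the function $v\mapsto g(\sqrt v)+\frac p2\ln(1-\rho v)$ is convex on $[0,1]$. The bracket in $F$ is therefore at least
$$
p\big(y/y_0-1-\ln(y/y_0)\big)\ge0.\tag{26}
$$

We need two further estimates. First, $g(t)\ge(1-\sigma)t\gamma\ge p\,\sigma t\gamma$, and so
$$
g(t)/p\ge c+\Phi(\sigma t)\ge c+(1-e^{-2c})/2.\tag{27}
$$
Second, put $z=2p/y_0\le0.02\,e^{2c}$. The assumption $t\le1-p$ gives $y_0\ge4p-5p^2$, so $z\le0.51$. Since $1-t^2\ge y_0(1-z)$,
$$
T\le\big(\ln4+2c-\ln(1-z)\big)/0.99.\tag{28}
$$

**Case $c\le0.1$.** Here $\rho t^2\le0.182$, which gives $T\le2.2\,t$. Also $c\ge0.49\,t^2$. If $s>2t$, then
$$
F\ge p(t^2-2.2\,ts+s^2)\ge0.
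$$
If $s\le2t$, then
$$
F\ge c(1-4\rho t^2)-4.4\,pt^2\ge(0.13-0.044)\,t^2>0.
$$

**Case $0.1\le c\le1$.** Here $z\le0.148$, so (28) gives $T\le1.57+2.03c$. The minimum over $y>0$ of the sum of (26) and $cy$ is
$$
p\ln(1+cy_0/p)\ge p\big(\ln(100c)-2c\big).
$$
Together with (27), this yields
$$
F/p\ge\ln(100c)-3.03c-1.57.
$$
The right side is concave in $c$ and positive at $c=0.1$ and $c=1$.

**Case $c\ge1$.** The sum of (26) and $cy$ increases for $y\ge2p$. Hence
$$
F/p\ge g(t)/p+z-1-\ln z+2c-T.
$$
By (27), $g(t)/p\ge c+0.43$. By (28) and $z\le0.51$, we have $T\le1.62+z+2.021c$. Finally, $-\ln z\ge\max\{0.67,\;3.91-2c\}$. Averaging these two bounds with weights $0.55$ and $0.45$ gives $-\ln z\ge2.128-0.9c$. Therefore
$$
F/p\ge0.079c-0.062>0.
$$
This proves (24) and completes the proof. ∎
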